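\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sS}{\mathsf{S}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title[A closed formula for the cup product on $\Hilb_n(\mathrm{K3})$]{A closed formula for the motivic cup product on Hilbert schemes of K3 surfaces and their deformations}
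\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the cup product on the Chow motive of the Hilbert scheme of points of a K3 surface in closed form. We deduce that tautological classes, Chern classes and diagonals generate a ring which injects into cohomology on any product of at most $b/2$ Hilbert schemes, where $b$ is the rank of the transcendental lattice. On an arbitrary projective variety of K3$^{[n]}$-type, we prove both results for the graded algebra associated with a multiplicative filtration of the motive.
\end{abstract}
\maketitle

\section{Introduction}

Negu\c{t}, Oberdieck and Yin \cite{NOY} proved that the Hilbert scheme $X$ of points of a K3 surface has a multiplicative Chow--K\"unneth decomposition, with divisors and Chern classes in the piece $A^*(X)_0$. They asked whether this piece injects into cohomology, and whether their results extend to other hyper-K\"ahler varieties. We sharpen their theorem to a formula for the product itself, and apply the formula to both questions. We begin with the model case of the surface.

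\subsection{K3 surfaces}
Let $S$ be a complex projective K3 surface and $c\in A^2(S)$ its Beauville--Voisin class. Let $\ft$ be its transcendental motive, twisted to weight $0$. It has rank $b=22-\rho(S)\geq2$ and carries the intersection form.

\begin{thm}[\cite{BV,Vo,Yin}]\label{thm:K3}
The projectors $c\times S$, $\Delta-c\times S-S\times c$ and $S\times c$ form a multiplicative Chow--K\"unneth decomposition. The subring of $A^*(S^m)$ generated by divisors and diagonals injects into cohomology for $m\leq2b+1$. It does so for all $m$ if and only if $\wedge^{b+1}\ft=0$, that is, if and only if $\h(S)$ is finite-dimensional in the sense of Kimura.
\end{thm}

We give $N=\Q\cdot1\oplus A^1(S)\oplus\Q\cdot c$ the Mukai pairing $(\gamma,\gamma')=-\int\gamma^\vee\gamma'$, and put $\Lambda=N\oplus\ft$.

\subsection{Multiplicativity}
Let $X=\Hilb_n(S)$, with universal ideal sheaf $I$ and Mukai vector $v=1+(1-n)c$. Define $p_i:\Lambda\to\h(X)(i)$ by:
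\[\sum_{i\geq0}p_i(\gamma)=-\int_S\gamma^\vee\ch(I)\sqrt{\td_S},\qquad p_0(\gamma)=(v,\gamma).\]
Thus $p_i(\gamma)\in A^i(X)$ for $\gamma\in N$, while $p_i|_\ft$ is given by the correspondence $\ch_{i+1}(I)$. We assign degree $i$ to $p_i$. These morphisms generate the algebra $\h(X)$.

For $f=\sum\gamma_ix^i/i!\in\Lambda[x]$, put $p(f)=\sum p_i(\gamma_i)$ and expand:
\[f(u\zeta+u\zeta^{-1})=f_0+\sum_{j\geq1}f_j(\zeta^j+\zeta^{-j}),\qquad f_j\in\Lambda[u].\]
Define a $\Q[u]$-valued linear functional $G=G_v$ on polynomials in the symbols $p_i(\gamma)$ by:
\begin{equation}\label{eq:G}
G\big(e^{p(f)}\big)=\exp\Big((v,f_0)-\frac12\sum_{j\geq1}j\,(f_j,f_j)\Big).
\end{equation}
It sends polynomials of degree $d$ to multiples of $u^d$. We call a polynomial \emph{invariant} if it is unchanged by the translations $p(f(x))\mapsto p(f(x+\xi))$, which correspond to tensoring $I$ with a line bundle from $X$. Every polynomial agrees on $X$ with an invariant one.

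\begin{thm}\label{thm:formula}
Let $X=\Hilb_n(S)$.
\begin{enumerate}
\item[(i)] Every invariant polynomial $\Phi$ satisfies:
\begin{equation}\label{eq:main}
\int_X\Phi=(-1)^n\,[u^{2n}]\,G(\Phi).
\end{equation}
\item[(ii)] The monomials of degree $i$ span a direct summand $\h^{2i}(X)$ of $\h(X)$. These summands form a multiplicative Chow--K\"unneth decomposition, with divisors and Chern classes in $A^*(X)_0$.
\end{enumerate}
\end{thm}

If $\Phi$ has $m$ arguments in $\ft$, then \eqref{eq:main} is an equality in $A^*(S^m)$. Its right side is a polynomial in the transcendental parts of the diagonals. Part (ii) is the main theorem of \cite{NOY}; it uses only the vanishing of \eqref{eq:main} in degrees other than $2n$. The values in degree $2n$ determine the product.

For example, $\ch_2(T_X)=2p_2(v)-(p_1,p_1)$. For $n=2$ the formula gives the known value $\int c_2^2=28^2-4+48=828$.

\subsection{Injectivity}
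Let $Y=\Hilb_{n_1}(S)\times\dots\times\Hilb_{n_k}(S)$. Let $\cR(Y)\subset A^*(Y)$ be the subring generated by the classes $p_i(\gamma)$, $\gamma\in N$, of all the factors, and by the Chern classes of all the complexes $R\Hom_S(I_a,I_{a'})$ with $1\leq a,a'\leq k$. It contains the divisors, the Chern classes of each factor, and the diagonal of any two equal factors.

\begin{thm}\label{thm:inj}\leavevmode
\begin{enumerate}
\item[(i)] If $2k\leq b$, then $\cR(Y)$ injects into $H^*(Y)$ for all $n_1,\dots,n_k$.
\item[(ii)] If $k>b$ and all $n_a\geq2$, then $\cR(Y)$ injects into $H^*(Y)$ if and only if $\h(S)$ is finite-dimensional.
\end{enumerate}
\end{thm}

The bound in (i) does not depend on the numbers of points. It allows ten factors when $\rho(S)=1$. The case $k=1$ applies to every $S$, and contains the Beauville--Voisin conjecture \cite{Be,Vo} for the Hilbert scheme. We do not settle the range $b/2<k\leq b$, nor the injectivity of all of $A^*(X)_0$.

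\subsection{Deformations}
A general projective deformation of the Hilbert scheme is not associated with any K3 surface. Formula \eqref{eq:main} still governs its motive.

\begin{thm}\label{thm:def}
Let $X$ be any projective hyper-K\"ahler variety of K3$^{[n]}$-type with $n\geq2$, and put $b=23-\rho(X)$. There is a Chow--K\"unneth decomposition of $X$ with the following properties.
\begin{enumerate}
\item[(i)] The filtration $F_d=\bigoplus_{i\leq d}\h^{2i}(X)$ is multiplicative.
\item[(ii)] There is a summand $\fv$ of $\h(X)(1)$, with a quadratic form, which realizes to $H^2(X)$ with the Beauville--Bogomolov form. Put $\Lambda=\Q v\oplus\fv$, where $(v,v)=2n-2$. Then the algebra $\mathrm{gr}^F\h(X)$ is generated by morphisms $p_i$ from $\Lambda$ which satisfy \eqref{eq:main}.
\item[(iii)] The ring generated by divisors, Chern classes of the factors and diagonals is contained in $\bigoplus_{s\geq0}A^*(X^k)_{2s}$. If $2k\leq b$, its projection to $A^*(X^k)_0$ injects into cohomology.
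\end{enumerate}
\end{thm}

This is weaker than what we prove for Hilbert schemes. We compute the integrals of monomials of degree at most $2n$, but we do not show that those of higher degree vanish. That vanishing would split the filtration multiplicatively, and (iii) would then give the Beauville--Voisin conjecture for $X$.

\subsection{Previous work}
Theorem \ref{thm:formula} (ii) is also due to Vial \cite{Vi} and Fu--Tian \cite{FT}. For $k=1$, injectivity was proved for $n$ bounded in terms of $b$ in \cite{Vo,Yin,FT}. Maulik and Negu\c{t} \cite{MN} proved it for all $n$ on the subring generated by the $p_i(\gamma)$ alone. A related conjecture for products is made in \cite{BFMS}.

Theorem \ref{thm:formula} uses the recursion of Ellingsrud--G\"ottsche--Lehn \cite{EGL} and Markman's monodromy operators \cite{M2}. Oberdieck \cite{Ob} used these operators to prove that the numerical integrals are universal. The covariance in \eqref{eq:G} is familiar from Kerov's central limit theorem \cite{IO}. The key identity \eqref{eq:disp} is the standard fact that inversion preserves displacement rank \cite{KKM}.

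Theorem \ref{thm:def} rests on the twisted sheaf of \cite{M3,MM}, which was applied to algebraic cycles in \cite{CM,SV}. B\"ulles \cite{Bu} used the diagonal formula of \cite{M1} to generate Chow motives. Our use of Arinkin's theorem follows \cite{ADM}. Maulik--Shen--Yin \cite{MSY} study cup products on homological motives of K3$^{[n]}$-type.

\subsection{Conventions}
We work over $\C$, and Chow groups have rational coefficients. As in \cite{NOY}, we set $A^i(X)_{2s}=A^i(\h^{2i-2s}(X))$. A class on a product is written as a function, such as $\kappa(x,y)$, and $\int_y$ denotes push-forward along the factor $y$.

Wick's rule expands $G(\Phi)$ as a sum over perfect matchings of the motivic arguments of $\Phi$. An identity for $G$ which holds for all quadratic spaces therefore holds matching by matching, and so applies to motives. We write $\langle\Phi\rangle_n$ for the right side of \eqref{eq:main}.

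\section{Hilbert schemes}\label{sec:hilb}

\subsection{}
Suppose that $(g,v)=1$, and put $\xi=p_1(g)$. The substitution $p(f(x))\mapsto p(f(x-\xi))$ turns any polynomial $\Phi$ into an invariant one, denoted $\overline\Phi$. It fixes the invariant polynomials. In this section we take $g=-c$. Then $\xi=0$ on $\Hilb_n$, so $\Phi$ and $\overline\Phi$ agree there. The Mukai vectors satisfy $v_n=v_{n-1}+g$.

We use two theorems of Markman on a smooth projective fine moduli space $M$ of stable sheaves on $S$, of dimension $2n$. By Grothendieck--Riemann--Roch, the relative complex $-R\Hom$ on $M\times M$ has Chern character:
\begin{equation}\label{eq:kappa}
\kappa=\sum_{i,j}(-1)^i(p_i,p_j)
\end{equation}
where $p_i$ and $p_j$ live on the two factors and their arguments are contracted. On the diagonal, $\kappa$ restricts to $\ch(T_M)-2$.
\begin{enumerate}
\item[(M1)] The class of the diagonal in $A^*(M\times M)$ is the Chern class $c_{2n}(\kappa)$ \cite{M1,MZ}.
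\item[(M2)] Let $M$ and $M'$ be two such spaces, with $n\geq2$. Every isometry $\sigma$ of complex Mukai lattices with $\sigma v=v'$ induces a ring isomorphism $H^*(M,\C)\cong H^*(M',\C)$. It preserves integrals and acts on invariant polynomials by $p_i(\gamma)\mapsto p_i(\sigma\gamma)$. See \cite{M2} and \cite[Section 2.2]{Ob}.
\end{enumerate}

\subsection{}
Consider an extra factor $S$, with coordinate $y$. By Theorem \ref{thm:K3}, the quotient $\h(S)/\h^4(S)$ is an algebra in which $\h^2(S)$ has square zero. We compute in this quotient. Let $\by$ be the middle K\"unneth projector, viewed as an element of $\Lambda\otimes\h^2(S)$. Terms quadratic in $\by$ are then zero. Put:
\[\bg=g-\by\,\partial_\tau,\qquad\lambda=\log(\tau-x).\]
Write $p+\bg$ for the substitution $p(f)\mapsto p(f)+(\bg,f(\tau))$. Write $\Res$ for the coefficient of $\tau^{-1}$ in the expansion at $\tau=\infty$.

\begin{lem}\label{lem:geom}
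For every polynomial $\Phi(\tau,p)$ we have:
\begin{equation}\label{eq:rec}
\int_{\Hilb_n}\Res\Phi(\tau,p)\,e^{p(\bg\lambda)}=\int_{\Hilb_{n-1}}\Res\Phi(\tau,p+\bg)\,e^{-p(\bg\lambda)}.
\end{equation}
\end{lem}

\begin{proof}
The nested Hilbert scheme parametrizes ideals $I\subset I'$ with $I'/I\cong\cO_y$. It is smooth of dimension $2n$; see \cite{EGL,MN}. Let $\tau$ be the first Chern class of the line bundle $I'/I$. Let $\pi_+$ and $\pi_-$ be the maps to $\Hilb_n\times S$ and $\Hilb_{n-1}\times S$.

Choose two-term locally free resolutions $V_1\to V_0$ of $I$ and $V_1'\to V_0'$ of $I'$. Through $\pi_+$, the nested scheme parametrizes lines in $V_1$ which map to zero in $V_0$. Through $\pi_-$, it parametrizes rank one quotients of $V_0'$ which kill $V_1'$. Both are zero loci of the expected dimension in a projective bundle. With $e(I)=\sum(-1)^ic_i(I)\tau^{1-i}$, the projective bundle formula gives:
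\[\pi_{+*}\tau^l=\Res\tau^le(I),\qquad\pi_{-*}\tau^l=\Res\tau^le(I')^{-1}.\]

In our quotient $\ch_i(I)=p_i(g)+p_{i-1}(\by)$, and hence $e(I)=e^{p(\bg\lambda)}$. Also $\ch(I)=\ch(I')-e^\tau\ch(\cO_\Delta)$, so the classes $p$ of $I$ are the classes $p+\bg$ of $I'$. Both sides of \eqref{eq:rec} therefore equal the push-forward of $\Phi(\tau,p)$ from the nested scheme.
\end{proof}

\begin{lem}\label{lem:gauss}
Equation \eqref{eq:rec} holds with the integrals replaced by $\langle\ \rangle_n$ and $\langle\ \rangle_{n-1}$.
\end{lem}

\begin{proof}
It suffices to take $\Phi=\tau^le^{p(f)}$, expanded in powers of $f$. Put $\tau=u(\eta+\eta^{-1})$. Then $\lambda_0=\log(u\eta)$ and $\lambda_j=-\eta^{-j}/j$. We have $(g,g)=(g,\by)=(v,\by)=0$ and $(g,v)=1$. Setting $F(\eta)=u\eta\exp\big(\bg,\sum_{j\geq1}f_j\eta^{-j}\big)$, we obtain from \eqref{eq:G}:
\begin{align*}
G_{v_n}\big(e^{p(f)+p(\bg\lambda)}\big)&=G_{v_n}\big(e^{p(f)}\big)\,F(\eta),\\
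e^{(\bg,f(\tau))}\,G_{v_{n-1}}\big(e^{p(f)-p(\bg\lambda)}\big)&=u^{-2}\,G_{v_n}\big(e^{p(f)}\big)\,F(\eta^{-1}).
\end{align*}
The difference of the two sides of \eqref{eq:rec} is thus:
\[(-1)^n[u^{2n}]\,G_{v_n}\big(e^{p(f)}\big)\Res\tau^l\big(F(\eta)+F(\eta^{-1})\big).\]

The derivative $\partial_\tau$ occurs at most once in $F$. Away from $0$ and $\infty$, each coefficient of $F$ therefore has at worst simple poles, located at $\eta=\pm1$. A rational function invariant under $\eta\mapsto\eta^{-1}$ has even order at these points. So each coefficient of $F(\eta)+F(\eta^{-1})$ is a polynomial in $\tau$, and the residue is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:formula}}
Put $\delta_n(\Psi)=\int\Psi-\langle\overline\Psi\rangle_n$. Clearly $\delta_0=0$. Assume that $\delta_{n-1}=0$, and apply both lemmas to $\Phi=(\tau-\xi)^l\,\overline\Psi$. This $\Phi$ is unchanged when $x$ and $\tau$ are translated together, so both residues in \eqref{eq:rec} are invariant polynomials. We conclude that:
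\[\delta_n\big(\Psi\cdot\Res\tau^le^{p(\bg\lambda)}\big)=0\qquad\text{for all }\Psi\text{ and all }l\geq0.\]

The terms of these residues without $\by$ are, up to sign, the Chern classes $c_{l+2}$ of the Chern character $\sum p_i(g)$. Together with $\xi$, they generate the ideal of all $p_i(g)$ with $i\geq1$. Modulo this ideal, the terms linear in $\by$ are nonzero multiples of $p_{l+1}(\by)$. Hence $\delta_n$ kills every monomial with a factor $p_i(\gamma)$, where $\gamma$ is $g$, a divisor, or a transcendental argument.

The remaining monomials involve only the $p_i(1)$. On them $\delta_n$ is a rational number, which can be computed in cohomology. For $n=1$ we have $p_1(1)=0$ and $p_2(1)=-c$. This agrees with $\langle p_1(1)^2\rangle_1=0$ and $\langle p_2(1)-\xi p_1(1)\rangle_1=-1$.

For $n\geq2$, work with the invariant polynomials of the space $H^*(S,\C)$. Let $\mathfrak a$ be the largest ideal killed by $\delta_n$. By (M2) it is stable under $O(v^\perp)$. It contains $p_1(H^2(S))$, hence $p_1(v^\perp)$. Modulo $\mathfrak a$, the classes $\overline p_i(\gamma)$ are then independent of the choice of $g$. They vanish for $\gamma=g$ and for $\gamma\in H^2(S)$, and the orbits of these vectors span $H^*(S,\C)$. So $\mathfrak a$ contains every element of positive degree. This proves (i).

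View a monomial $\mu$ as a morphism from a twist of $\ft^{\otimes m}$ to $\h(X)$. By (M1) and \eqref{eq:kappa}, the identity of $\h(X)$ is a finite sum:
\begin{equation}\label{eq:id}
\mathrm{id}=\sum\mu'\circ\Gamma\circ{}^t\mu
\end{equation}
with $\deg\mu+\deg\mu'=2n$, for suitable morphisms $\Gamma$. Let $P_i$ collect the terms with $\deg\mu'=i$. By (i), $P_i$ kills the monomials of degree different from $i$. It therefore fixes those of degree $i$.

Thus the $P_i$ are orthogonal projectors. They lift the K\"unneth projectors, and their images multiply as claimed. Divisors and Chern classes of codimension $i$ are polynomials of degree $i$, which proves (ii). The decomposition is that of \cite{NOY}, since the derivation $\widetilde h$ of \cite[Section 4]{NOY} multiplies $p_i$ by $i$. \qed

\section{Injectivity}

\subsection{}
We state the argument in a form which also applies to deformations. Let $N$ be a rational quadratic space. Let $\ft$ be a Chow motive with a nondegenerate symmetric form, whose cohomology $T$ is concentrated in degree $0$ and has dimension $b$. Put $\Lambda=N\oplus\ft$.

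A \emph{Gaussian algebra} is a commutative algebra $\fA$ in Chow motives, with a trace $\int$ and morphisms $p_i:\Lambda\to\fA(i)$, such that:
\begin{itemize}
\item $p_0=(v,\cdot)$ and $p_1(g)=0$, for some $v,g\in N$ with $(g,v)=1$;
\item formula \eqref{eq:main} holds;
\item the identity has the form \eqref{eq:id}, where ${}^t\mu$ denotes pairing with $\mu$ under the trace.
\end{itemize}

\begin{prop}\label{prop:inj}
Let $\fA_1,\dots,\fA_k$ be Gaussian algebras with the same $\Lambda$, and assume $2k\leq b$. In the Chow ring of $\fA_1\otimes\dots\otimes\fA_k$, let $\cR$ be the subring generated by the $p_i^a(\gamma)$ for $\gamma\in N$ and by:
\[\kappa_d^{aa'}=\sum_{i+j=d}(-1)^i(p_i^a,p_j^{a'})_\ft.\]
Then $\cR$ injects into cohomology.
\end{prop}

For a perfect matching $\pi$ of $\{1,\dots,m\}$ and a quadratic space or motive $U$, let $\Delta_\pi^U$ be the corresponding product of forms on $U^{\otimes m}$. Put $d_\pi=\prod_{\{i,j\}\in\pi}(z_i+z_j)$. For $U=\C^{2k}$ with its standard form, let $W$ be the space of all vectors $(\Delta_\pi^U(t))_\pi$ with $t\in U^{\otimes m}$.

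\begin{lem}\label{lem:pos}
Let $\Phi_\pi\in\C[[z_1,\dots,z_m]]$ satisfy $(d_\pi\Phi_\pi)_\pi\in W[[z]]$ and $\sum_\pi\Phi_\pi\Delta_\pi^T=0$. Then all $\Phi_\pi$ vanish.
\end{lem}

\begin{proof}
Since $2k\leq b$, we can embed $U$ isometrically in $T_\C$. Restricting the relation to $U$ shows that $(d_\pi\Phi_\pi)_\pi$ lies in the kernel of the form $\sum_\pi w_\pi w_\pi'/d_\pi$ on $W$. The space $W$ is defined over $\mathbb R$, and the form is positive definite at $z=(1,\dots,1)$. Its determinant is therefore a nonzero rational function, so its kernel is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inj}]
Let $P\in\cR$ be homologically trivial. Choose indices $a_1,\dots,a_m$, and let $E_i$ be the function $e^{z_ix}$ on the factor $a_i$. By \eqref{eq:main}:
\begin{equation}\label{eq:pair}
\int P\prod_{i=1}^mp^{a_i}(E_i)\big|_\ft=\sum_\pi\Phi_\pi(z)\,\Delta_\pi^\ft
\end{equation}
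where the $\Phi_\pi$ are given by Wick's rule, and each closed loop contributes $b$. The homologically trivial elements of $\cR$ form an ideal. So by \eqref{eq:id} it suffices to show that \eqref{eq:pair} always vanishes. It does vanish in cohomology. By Lemma \ref{lem:pos}, it remains to prove that $(d_\pi\Phi_\pi)_\pi\in W[[z]]$.

Passing to invariant polynomials multiplies $p^{a_i}(E_i)$ by $e^{-z_i\xi_{a_i}}$. It multiplies $\sum_d\kappa_d^{aa'}$ by $e^{\xi_a-\xi_{a'}}$. The $\xi_a$ only involve $N$, and $G$ is the product of a functional for $N$ and a functional $G_\ft$ for $\ft$. Hence $(\Phi_\pi)_\pi$ is a $\Q[[z]]$-linear combination of the $u$-coefficients of the vectors:
\[G_\ft\Big(P'\prod_ip^{a_i}(E_i)\Big),\qquad P'\text{ a monomial in the }\kappa_d^{aa'}.\]
Here the factor $a$ has its own parameter $u_a$.

Let $Q$ be the form on $\Q[x]^{\oplus k}$ which equals $-\sum_jjf_jh_j$ on each summand, and let $D=\partial_x$. From $jf_j=u\big((Df)_{j-1}-(Df)_{j+1}\big)$, a telescoping sum gives on each summand:
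\[Q(Df,h)+Q(f,Dh)=-u\big((Df)_0(Dh)_1+(Df)_1(Dh)_0\big).\]
So the form $\Xi=D^*Q+QD$ is pulled back from $U=\C^{2k}$ by a $\C[u_1,\dots,u_k]$-linear map.

A linear combination of the $\kappa_d^{aa'}$ with formal coefficients has the form $\frac12K(p,p)$. Here $K\in\mathrm{Sym}^2(\Q[x]^{\oplus k})$, and each of its entries is a function of the difference of the two variables. This says that $DK+KD^*=0$. Summing over the loops and chains in Wick's rule gives:
\[G_\ft\Big(e^{K(p,p)/2}\prod_ip^{a_i}(E_i)\Big)=\det(1-KQ)^{-b/2}\sum_\pi\Delta_\pi^\ft\prod_{\{i,j\}\in\pi}Q_K(E_i,E_j)\]
where $Q_K=Q(1-KQ)^{-1}=(1-QK)^{-1}Q$. Moreover:
\begin{equation}\label{eq:disp}
(1-QK)(D^*Q_K+Q_KD)(1-KQ)=\Xi-Q(KD^*+DK)Q=\Xi.
\end{equation}

Since $DE_i=z_iE_i$, it follows that $(z_i+z_j)Q_K(E_i,E_j)=(t_i,t_j)$, where $t_i$ is the image in $U$ of $(1-KQ)^{-1}E_i$. Therefore $d_\pi\prod Q_K(E_i,E_j)=\Delta_\pi^U(t_1\otimes\dots\otimes t_m)$. Taking coefficients in $K$ and $u$ proves the claim.
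\end{proof}

\subsection{Proof of Theorem \ref{thm:inj}}
Part (i) follows from Theorem \ref{thm:formula}, formula \eqref{eq:kappa} and Proposition \ref{prop:inj}. If $\h(S)$ is finite-dimensional, then \eqref{eq:pair} vanishes for every $k$ by Theorem \ref{thm:K3}.

Conversely, let $k>b$ and assume injectivity. The determinant of the matrix $((p_1^a,p_1^{a'})_\ft)_{a,a'\leq b+1}$ lies in $\cR(Y)$ and is homologically trivial, so it is zero. It is the image of a tensor $e\in(\mathrm{Sym}^2\ft)^{\otimes(b+1)}$.

Let $H$ be ample on $S$. By \eqref{eq:main}, the pairing on $\mathrm{Sym}^2\ft$ given by integration against $p_1(H)^{2n_a-4}$ is a nonzero multiple of the sum of the three matchings. That sum has eigenvalues $2$ and $b+2$, so the pairing is nondegenerate. Hence $e=0$.

In the free vector space on matchings, the Specht module of shape $(2^{b+1})$ occurs once. It contains both $e$ and the antisymmetrizer which defines $\wedge^{b+1}\ft$. Being irreducible, it is generated by $e$. Thus $\wedge^{b+1}\ft=0$. \qed

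\section{Deformations}\label{sec:def}

\subsection{}
From now on $n\geq2$ and $r=2n-2$. Let $\psi^k$ act on $A^i$ by $k^i$. The nested Hilbert scheme is not available on a general deformation, and relation (c) below takes its place.

\begin{thm}\label{thm:kappa}
Every projective variety $X$ of K3$^{[n]}$-type carries a class $\kappa\in A^*(X\times X)$ with the following properties.
\begin{enumerate}
\item[(a)] $\kappa_0=r$, $\kappa_1=0$, $\kappa(y,x)=\psi^{-1}\kappa(x,y)$ and $\kappa(x,x)=\ch(T_X)-2$.
\item[(b)] $c_{2n}(\kappa)=\Delta$.
\item[(c)] For all positive integers $k_1,\dots,k_l$ with sum $2n-1$:
\[\int_y\kappa(y,z)\prod_i\psi^{k_i}\kappa(x_i,y)\td(y)=-\frac12\sum_{i:\,k_i=1}\kappa(x_i,z)\int_y\prod_{j\neq i}\psi^{k_j}\kappa(x_j,y)\td(y).\]
\item[(d)] In cohomology, $\kappa$ is a parallel transport of the class \eqref{eq:kappa} of a moduli space of sheaves, normalized by $p_1(v)=0$.
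\end{enumerate}
\end{thm}

We first prove (c) on one variety, as an exact triangle of rigid objects. It expresses the fact that no differential on a curve has a single simple pole.

\subsection{}
Let $\mathrm{Pic}(S)=\mathbb ZH$, with $H$ ample and $H^2=r$. Let $\cC\to B=|H|\cong\mathbb P^n$ be the universal curve. Its fibers are integral of genus $n$. Let $X_0\to B$ be the moduli space of sheaves with Mukai vector $(0,H,1)$, and let $E$ be a universal sheaf. Fix $E_0\in X_0$ and put $\Theta=\det R\Hom_S(E_0,E)$.

Set $m=2n-1$. Pushing forward along $X_0$, define:
\[\sS=R\pi_*(E^{\boxtimes r}\otimes\Theta)\in D^b_{\mathfrak S_r}(S^r),\qquad\sK=R\pi_*(E^{\boxtimes m}\boxtimes E^\vee\otimes\Theta)\in D^b_{\mathfrak S_m}(S^m\times S).\]

\begin{prop}\label{prop:triangle}
The object $\sK$ is a shifted sheaf, and $\Ext^1_{\mathfrak S_m}(\sK,\sK)=0$. There is an exact triangle:
\[\sK[2]\to\Ind_{\mathfrak S_r}^{\mathfrak S_m}(\sS\boxtimes\cO_\Delta)\to\sK.\]
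\end{prop}

Let $\Psi:D^b_{\mathfrak S_l}(S^l)\to D^b(\Hilb_l)$ pull back to the isospectral Hilbert scheme, push forward, and take anti-invariants. It is an equivalence \cite{BKR,Ha}. We need three further facts.
\begin{enumerate}
\item[(1)] $\Psi\Ind(A\boxtimes\cO_\Delta)$ is obtained by pulling $\Psi A$ back to the nested Hilbert scheme and applying $R\pi_{+*}$. Indeed, the nested isospectral scheme is the fiber product of the nested scheme with the smaller isospectral scheme. Its structure sheaf has derived push-forward $\cO$ on the larger one \cite[Section 3]{Ha}.
\item[(2)] \'Etale locally over $B$, the compactified Jacobian $J$ carries a Cohen--Macaulay Poincar\'e sheaf $\cP$ on $J\times_BJ$, flat over both factors. The push-forward of $\cP_{12}\otimes\cP_{23}^\vee$ along the middle factor is $\cO_\Delta\otimes\det H^1(\cO_C)[-n]$ \cite[Theorems A and C]{Ar}. Here $\det H^1(\cO_C)=\cO_B(-n-1)$.
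\item[(3)] $\Psi(E^{\boxtimes l})$ is a maximal Cohen--Macaulay sheaf on $\Hilb_l(\cC/B)\times_BX_0$, flat over $X_0$. Its fiber at $(Z,F)$ is $\det H^0(F|_Z)$ when $F$ is a line bundle. Locally over $B$, and up to line bundles from the factors, it is the pullback of $\cP$ under the Abel map $Z\mapsto I_Z^\vee$ \cite[Section 4]{Ar}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:triangle}]
Let $\Gr$ be the Grassmannian of pencils in $|H|$. It maps to $\Hilb_r$ by the base locus $D$. Let $Y'$ be the variety of pairs $(C,D)$ with $D\in|\omega_C|$; it is a $\mathbb P^1$-bundle over $\Gr$. Write $\cO(i,j)=\cO_{\Gr}(i)\otimes\cO_B(j)$. Then:
\[\omega_{Y'/\Gr}=\cO(1,-2),\qquad\cO_C(D)=H\otimes\cO(1,-1)=\omega_{\cC/B}\otimes\cO(1,-2).\]

Put $d(F)=\det R\Gamma(F)$. A point of $S$ contributes $\cO_B(1)$ to such a determinant. Numerically, $[E_0]=1-H^{-1}+n[\mathrm{pt}]$ and $H+H^{-1}-2=r[\mathrm{pt}]$. Since $\chi(F\otimes H^{-1})=3-2n$, we get:
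\begin{gather*}
\Theta=d(F)\,d(F\otimes H)^{-1}\otimes\cO(0,n),\\
\det H^0(F|_D)=d(F)\,d(F\otimes H^{-1})^{-1}\otimes\cO(1,-1)^{3-2n}.
\end{gather*}
Multiplying these gives:
\begin{equation}\label{eq:line}
\det H^0(F|_D)\otimes\Theta\otimes\det H^1(\cO_C)=\cO(1-r,-2).
\end{equation}

Up to normalization, $\Theta$ is the Poincar\'e bundle of $\omega_C^{-1}$. The normalizing line bundles from $X_0$ cancel in $\sS$ and in $\sK$, because both integrands have weight zero in $E$.

\emph{The object $\sS$.} First push forward along $X_0\to B$. By (2) and (3), the result is a line bundle on the derived fiber of the Abel map over $\omega_C$, placed in degree $n$. The Abel map is the projectivization of the two-term complex $R\Gamma$, whose cohomology is locally free along this section. So the derived fiber is $Y'$, with excess bundle $H^1(\cO_C(D))=\cO(1,-2)$.

By \eqref{eq:line}, the cohomology sheaves on $Y'$ are $\cO(-r,0)\otimes\omega_{Y'/\Gr}$ in degree $n$ and $\cO(-r,0)$ in degree $n-1$. Thus $\Psi\sS$ has two cohomology sheaves, in degrees $n-1$ and $n+1$. Both equal $\cO_{\Gr}(-r)$.

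Put $\sS_0=\Psi^{-1}\cO_{\Gr}(-r)$. The isospectral scheme is finite and flat over $\Hilb_r$. The variety $\Gr$ has Picard rank one, so it is finite over $\mathrm{Sym}^rS$. Hence $\sS_0$ is a sheaf.

\emph{The object $\sK$.} Here $E^\vee[1]=F^\vee\otimes\omega_{\cC/B}$, and the Abel map in degree $m=2n-1$ is smooth \cite{AK}. So (2) and (3) give a line bundle, in degree $n+1$, on:
\[Y=\{(C,Z,y):I_Z\cong I_y\otimes\omega_C^{-1}\}.\]
By duality, $\Hom(I_y,\omega_C)$ has dimension $n$, so it equals $H^0(\omega_C)$. Hence $Y=Y'\times_B\cC$, with $I_Z=I_y(-D)$. This variety is a projective bundle over $\cC$, so it is smooth of dimension $2n$. The line bundle is \eqref{eq:line} tensored with $\omega_{\cC/B}(-D)|_y=\cO(-1,2)$, which is $\cO(-r,0)$.

The variety $Y$ is also the base change of the nested Hilbert scheme to $\Gr$, and it has the expected dimension. Fact (1) now gives $\sK=\Ind(\sS_0\boxtimes\cO_\Delta)[-n-1]$. This is a shifted sheaf, and the triangle follows.

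\emph{Rigidity.} Since $m>H^2$, a subscheme $Z$ lies on at most one curve of $|H|$. So $Y$ embeds in $\Hilb_m\times S$. It is birational to $\Gr\times S$, hence Lagrangian for the difference of the symplectic forms. Moreover $H^1(\cO_Y)=H^0(\Omega_Y^1)=0$. The push-forward of a line bundle on $Y$ therefore has no self-extensions.
\end{proof}

\subsection{}
Let $\mathcal X\to\mathrm{Def}$ be the Kuranishi family of $X_0$. The class $c_1(\Theta)$ modulo $r$ defines a $\mu_r$-gerbe over $\mathcal X$. We work on this gerbe, which does not change rational Chow groups.

On the central fiber, replace $E$ by $E\otimes\Theta^{1/r}$. This absorbs the factor $\Theta$ in $\sS$ and $\sK$. The complex $\cW=R\Hom_S(E,E)$ on $X_0\times X_0$ then has trivial determinant.

Let $\Phi:D^b(S)\to D^b(X_0)$ be the functor with kernel $E$, and $\Phi^R$ its right adjoint. By \cite[Theorem A]{ADM}:
\begin{equation}\label{eq:P}
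\Phi^R\Phi\cong\mathrm{id}\oplus\mathrm{id}[-2]\oplus\dots\oplus\mathrm{id}[-r].
\end{equation}
Up to an even shift, $\cW$ is the kernel of $\Phi\Phi^R$. By adjunction, $\Ext^*(\cW,\cW)$ and $\Ext^*(\cW,\cO_\Delta)$ are sums of even shifts of $HH^*(S)$. They vanish in odd degrees, and $\dim\Ext^2(\cW,\cW)=24$.

We shall repeatedly use a consequence of base change. Given two families of perfect complexes with $\Ext^1(A_0,A_0')=0$, every morphism $A_0\to A_0'$ extends to a neighborhood, and isomorphisms extend to isomorphisms. In particular, every formal or analytic deformation of $\cW$ satisfies:
\begin{equation}\label{eq:ends}
{}^t\cW\cong\cW^\vee[-2],\qquad\mathcal H^2(\cW)=\cO_\Delta.
\end{equation}

\begin{lem}\label{lem:extend}
After shrinking $\mathrm{Def}$, the complex $\cW$ extends to a perfect complex on $\mathcal X\times_{\mathrm{Def}}\mathcal X$.
\end{lem}

\begin{proof}
We first check that $\cW$ is semiregular. The $24$-dimensional space $HH^2(S)\oplus H^2(\cO_{X_0})^{\oplus2}$ maps to $\Ext^2(\cW,\cW)$. The semiregularity map sends the image of $(\alpha,s,s')$ to the operator $\Phi\alpha\Phi^R+s\,\Phi\Phi^R+\Phi\Phi^Rs'$ on cohomology. There $\Phi$ is injective and $\Phi^R$ is surjective.

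Suppose that this operator is zero. Then $s$ preserves the image of $\Phi$. That image meets $H^{\geq4}(X_0)$ trivially, since $v^\perp\cong H^2(X_0)$. But if $s\neq0$, then $s\,\Phi(v^\perp)$ is a nonzero subspace of $H^{\geq4}(X_0)$. So $s=0$, and by symmetry $s'=0$. Then $\alpha=0$, because $HH^2(S)$ acts faithfully on $HH_*(S)$. Thus the semiregularity map is injective.

The class $\ch(\cW)$ remains of Hodge type over $\mathrm{Def}$, by its monodromy invariance \cite{M2}, \cite[Section 3]{M3}. A semiregular twisted perfect complex whose Chern character remains of Hodge type extends to all orders; see \cite[Corollary 2.25 and Remark 2.26]{Pr}, and also \cite{Pe}.

For convergence we use the vector bundle of \cite{M3}. Let $\beta$ be the blow-up of the diagonal, with exceptional divisor $D$. By \eqref{eq:ends}, near the diagonal $\cW$ is locally a complex $V_0\to V_1\to V_2$ whose outer terms have rank one. The entries of each map generate the ideal of the diagonal.

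Hence $L\beta^*\cW$ has cohomology $\cO_D$ in degree $2$. In degree $1$ it has an extension of a vector bundle $V$ by the torsion sheaf $\cO_D(D)$. Since $R\beta_*$ kills $\cO_D(D)$ and $\cO_D(2D)$, we have $\cW=R\beta_*V(D)[-1]$.

Projective bundles, smooth blow-ups, and products of regular manifolds keep their structure under small deformations. So every small deformation of $\mathbb P(V)$ is a projective bundle over the blow-up of the diagonal of some $X_t\times X_t$. The resulting map from the Kuranishi space of $\mathbb P(V)$ to $\mathrm{Def}$ has a formal section, by the above. It has a convergent section by Artin approximation \cite{Art}. This extends $V$ as a twisted bundle, and hence extends $\cW$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kappa}}
Let $X_t$ be a projective fiber near $X_0$, and put $\kappa=-\ch(\cW_t)$. Property (d) is clear.

By \eqref{eq:ends}, the restriction of $\cW_t$ to the diagonal has cohomology $\cO$ in degrees $0$ and $2$. In degree $1$ it has a bundle of rank $2n$, which surjects onto $\mathrm{Tor}_1(\cO_\Delta,\cO_\Delta)=\Omega^1$. This proves (a).

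Property (b) is the lemma behind (M1); see \cite{M1,MZ}. That lemma applies to any three-term complex of vector bundles of rank $2-2n$ such that the complex and its dual both have a line bundle on $\Delta$ as top cohomology.

Define $\sS_t$ and $\sK_t$ on powers of $X_t$ like $\sS$ and $\sK$, using $\cW_t(x_i,y)$ in place of $E$ and $\cW_t(y,z)$ in place of $E^\vee$. Put $\mathsf I_t=\Ind(\sS_t\boxtimes\cW_t)$. At $t=0$, the objects $\sK_t$ and $\mathsf I_t$ are the transforms of $\sK$ and $\Ind(\sS\boxtimes\cO_\Delta)$ under the kernel $(E^\vee)^{\boxtimes m}\boxtimes E$.

By \eqref{eq:P}, this transform preserves equivariant $\Ext^{\leq1}$ between sheaves. So the first map in Proposition \ref{prop:triangle} extends to $\sK_t[2]\to\mathsf I_t$, and its cone is isomorphic to $\sK_t$. Hence $[\mathsf I_t]=2[\sK_t]$ in equivariant $K$-theory.

Take a permutation of cycle type $(k_1,\dots,k_l)$. Restrict to its fixed locus, and take the Chern character of its trace. A $k$-cycle acting on $\cW^{\otimes k}$ has trace $\psi^k\cW$. The trace on $\mathsf I_t$ is a sum over the fixed letters. Grothendieck--Riemann--Roch now gives (c).

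Finally, every component of the moduli space of polarized varieties of K3$^{[n]}$-type meets every nonempty open subset of $\mathrm{Def}$ \cite{AV}. So any given $X$ lies in an irreducible projective family on which the theorem holds over a Euclidean open set. Cycles and rational equivalences are parametrized by countably many varieties. Hence a suitable $\kappa$ exists on the geometric generic fiber, and it specializes to $X$; see \cite[Section 3.1]{Vo2}. \qed

\section{Motivic decompositions}

\subsection{}
Let $X$ and $\kappa$ be as in Theorem \ref{thm:kappa}, and fix $x_0\in X$. Put:
\[\nu(y)=\kappa(x_0,y),\qquad\kappa'(x,y)=\kappa(x,y)-\frac1r\,\psi^{-1}\nu(x)\cdot\nu(y),\qquad L=-\kappa_2'.\]
The class $\kappa'$ starts in codimension $2$, and vanishes when either argument is $x_0$. By (d), the cohomology class of $L$ is the inverse of the Beauville--Bogomolov form.

Relation (c) is linear in each factor, so each factor may be replaced by its $\nu$-part or its $\kappa'$-part. The class $\kappa(x_i,z)$ on the right then becomes $r$ for two $\nu$-parts, $\kappa'(x_i,z)$ for two $\kappa'$-parts, and $0$ otherwise.

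In this section a \emph{monomial} is a product of classes $\nu_i(y)$ and $\kappa_{i+1}'(x_j,y)$, with distinct variables $x_j$. Both kinds of factor are given degree $i$.

\begin{prop}\label{prop:int}
Let $\mu$ be a monomial. If $\deg\mu<2n$, then $\int_y\mu=0$. If $\deg\mu=2n$, then $\int_y\mu=\langle\overline\mu\rangle_n$. On the right we take $g=v/r$ and read:
\[\nu_i=p_i(v),\qquad-\kappa_{i+1}'(x_j,\cdot)=p_i(\gamma_j),\qquad(v,\gamma_j)=0,\qquad(\gamma_j,\gamma_{j'})=L(x_j,x_{j'}).\]
\end{prop}

We rewrite (c) as a linear system, prove a uniqueness statement for it, and exhibit a solution.

\subsection{}
Put $\ell=\nu/r\in1+A^{\geq2}(X)$. The expressions $\ell^{-k}\psi^k\nu$ and $\ell^{-k}\psi^k\kappa'/k$ are polynomials in $k$. Let $q_i$ and $q_i'$ be their $i$-th finite differences at $k=0$, and give them degree $i$. Then $q_0=r$ and $q_1=q_0'=0$. Modulo higher codimension:
\[q_i=i!\,\nu_i,\qquad q_i'=i!\,\kappa_{i+1}'.\]
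Newton's formula at $k=-1$ gives $\ell\psi^{-1}\nu=\sum(-1)^iq_i$ and $-\ell\psi^{-1}\kappa'=\sum(-1)^iq_i'$.

For a product $\varphi$ of these classes, put $J(\varphi)=\int_y\varphi\,\ell^r\td$. If $\deg\varphi\leq2n-1$, then $\varphi\ell^{2n-1}$ is a combination of the products which occur in (c). The two parts of the factor $\kappa(y,z)$ then give:
\begin{gather}
\sum_{i\geq1}(-1)^iJ\big(q_i'(z)\varphi\big)=-\frac12\sum_{q_i'(x)\mid\varphi}(-1)^i\,i\,\kappa'(x,z)\,J\big(\varphi/q_i'(x)\big),\label{eq:S1}\\
J\Big(\big(2r+2n-1+2\sum_{i\geq2}(-1)^iq_i\big)\varphi+\partial\varphi\Big)=0.\label{eq:S2}
\end{gather}
Here $\partial$ is the derivation $r\ell\,\partial/\partial(\psi^1\nu)$. Explicitly:
\[\partial q_i=(-1)^{i-1}ir-i(q_i+q_{i-1}),\qquad\partial q_i'=-i(q_i'+q_{i-1}').\]

\begin{lem}\label{lem:unique}
Let $\delta$ solve \eqref{eq:S1} and \eqref{eq:S2}, with $\kappa'$ replaced by $-L$. Suppose that $\delta$ vanishes in degree greater than $2n$, and on the products of degree $2n$ without primed factors. Then $\delta=0$.
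\end{lem}

\begin{proof}
We use induction on the total degree $s$ of the primed factors. Let $q_l'(z)\varphi$ have degree $2n$ and primed degree $s$. In \eqref{eq:S1}, the terms on the left with $i>l$ vanish for degree reasons. The terms with $i<l$ vanish by induction, and so does the right side. Hence $\delta(q_l'(z)\varphi)=0$.

Now fix a primed product $\varphi'$ of degree $s$, and put $M=2n-1-s$. The functional $\varphi\mapsto\delta(\varphi'\varphi)$ factors through the quotient of $\Q[q_2,q_3,\dots]$ by the elements of degree greater than $M$. By \eqref{eq:S2} and induction, it kills the image of the truncation to degree at most $M$ of:
\[\mathcal D=2r+M+\sum_{i\geq2}(-1)^i(2q_i-rb_i)-\sum_{i\geq2}q_ib_i-\sum_{i\geq3}q_{i-1}b_i,\qquad b_i=i\frac{\partial}{\partial q_i}.\]

Give the polynomial ring the Euclidean product for which $q_i$ is adjoint to $rb_i/2$. The first sum is skew-adjoint. The second is the degree operator, so it is at most $M$. By Cauchy--Schwarz, the quadratic form of the third is bounded by that of the second. Therefore:
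\[(\mathcal D\varphi,\varphi)\geq(2r-M)|\varphi|^2\geq(2n-3)|\varphi|^2.\]
So the truncation of $\mathcal D$ is an invertible rational matrix, and the functional is zero.
\end{proof}

\subsection{}
Let $\Lambda$ be any quadratic space containing $v$. Put $w=1+x$ and $\psi_k(\gamma)=p(\gamma w^k)$ for $k\in\mathbb Z$. Define $\widetilde G$ by \eqref{eq:G}, but take the Fourier coefficients after the substitution $w=(1+u\zeta)(1+u\zeta^{-1})$. Put:
\[Z(\Phi)=(-1)^n[u^{2n}]\,(1-u^2)^2\,\widetilde G(\Phi).\]
Since $x=u(\zeta+\zeta^{-1})+u^2$, the functional $Z$ vanishes in degree greater than $2n$. It equals $\langle\ \rangle_n$ in degree $2n$.

\begin{lem}\label{lem:Z}
Let $f=\sum_{k\geq1}\gamma_kw^k$, where $\gamma_k$ has weight $k$. The part of weight $2n-1$ of the following expression is zero:
\[Z\Big(\big(\psi_{-1}(\gamma)+\tfrac12(\gamma,\gamma_1)\big)e^{p(f)}\Big).\]
\end{lem}

\begin{proof}
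Put $\Sigma_\pm=\sum_{j\geq1}j(-u)^{\pm j}f_j$. Evaluating $\zeta\partial_\zeta f$ at $\zeta=-u$, where $w=0$, gives $\Sigma_+-\Sigma_-=(1-u^2)\gamma_1$. The Fourier coefficients of $1/w$ are $(-u)^j/(1-u^2)$. So the expression equals:
\[(-1)^n[u^{2n}]\,(1-u^2)\,\Pi(u),\qquad\Pi=\big(\gamma,v-\tfrac12(\Sigma_++\Sigma_-)\big)\,\widetilde G\big(e^{p(f)}\big).\]
Replacing $u$ by $u^{-1}$ multiplies $w$ by $u^{-2}$. In weight $2n-1$ we therefore have $\Pi(u^{-1})=u^{2-4n}\Pi(u)$. Hence the coefficients of $u^{2n}$ and $u^{2n-2}$ in $\Pi$ agree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:int}]
If $\varphi$ has $m$ primed factors, let $J_j(\varphi)$ be the component of $J(\varphi)$ in $A^{m+j}(X^m)$. It vanishes for $\deg\varphi>2n+j$. For $\deg\varphi=2n+j$, it is the integral of the leading monomial of $\varphi$.

If $J_{j'}=0$ for all $j'<j$, then $J_j$ solves \eqref{eq:S1} and \eqref{eq:S2} with $-L$ in place of $\kappa'$. Lemma \ref{lem:unique} and induction on $j$ give $J_j=0$ for all $j<0$. This is the first assertion.

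Lemma \ref{lem:Z} says that $Z$ satisfies relation (c), if we read $\psi^k\nu$ as $\psi_k(v)$, read $-\psi^k\kappa'(x_j,y)/k$ as $\psi_k(\gamma_j)$, and replace $\kappa'(x,z)$ by $-L$. So $\varphi\mapsto Z(\varphi\ell^r)$ solves the same system as $J_0$. In this model, the leading terms of $q_i$ and $-q_i'$ are $i!\,\overline p_i(v)$ and $i!\,\overline p_i(\gamma_j)$.

On products of degree $2n$ without primed factors, both solutions are numbers. They agree by (d), (M2) and Theorem \ref{thm:formula}. Lemma \ref{lem:unique} shows that the two solutions are equal.
\end{proof}

\subsection{}
We also need a substitute for \eqref{eq:kappa}.

\begin{lem}\label{lem:factor}
There is a class $\Upsilon\in A^{\geq4n-2}(X\times X)$ with $\kappa'=\kappa'\circ\Upsilon\circ\kappa'$.
\end{lem}

\begin{proof}
Let $H$ be ample on $X$ and put $\theta=H^{2n-1}$. Define $\eta(y)=\int_x\theta(x)\kappa'(x,y)$ and $\eta^*(y)=\int_z\kappa'(y,z)\theta(z)$. Both classes start with a nonzero multiple of $H$. In particular $e=\int\eta\theta\neq0$.

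Apply (c) to $\kappa'$-parts, with all $k_i=1$, and integrate $r$ of the variables against $\theta$. This gives:
\[-2\int_y\kappa'(x,y)\,\eta^r\td\,\kappa'(y,z)=C\kappa'(x,z)+r\chi(x)\eta(z)\]
where $C=\int\eta^r\td$ and $\chi(x)=\int_y\kappa'(x,y)\eta^{r-1}\td$.

Integrating against $\theta(x)\theta(z)$ gives $(r+1)Ce=-2\int\eta^{r+1}\eta^*\neq0$. Integrating against $\theta(z)$ alone gives $\chi(x)=\int_y\kappa'(x,y)\theta'(y)$ for some $\theta'\in A^{\geq2n-1}(X)$. We may take $\Upsilon=-C^{-1}\big(2\Delta_*(\eta^r\td)+r\,\theta'\times\theta\big)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
View monomials as morphisms from twists of $\h(X^m)$ to $\h(X)$. By Lemma \ref{lem:factor}, $\kappa_d$ is a sum of terms $\mu'\circ\Gamma\circ{}^t\mu$ with $\deg\mu+\deg\mu'\leq d$. By (b), the identity has the form \eqref{eq:id} with $\deg\mu+\deg\mu'\leq2n$. Let $\Pi_d$ collect the terms with $\deg\mu'\leq d$. The other terms have $\deg\mu<2n-d$. Therefore:
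\begin{enumerate}
\item[($*$)] $\Pi_d$ fixes everything which pairs to zero with the monomials of degree less than $2n-d$.
\end{enumerate}

By Proposition \ref{prop:int}, this includes all monomials of degree at most $d$. Hence $\Pi_{d'}\Pi_d=\Pi_d$ for $d\leq d'$. The images $F_d$ of the $\Pi_d$ are nested direct summands, and $F_d$ is spanned by the monomials of degree at most $d$. So $F_d\cdot F_{d'}\subset F_{d+d'}$.

Since $\kappa'(x_0,y)=0$, the cohomology of $F_d$ is contained in $H^{\leq2d}(X)$. By ($*$) the two are equal. Choosing complements of $F_{d-1}$ in $F_d$ gives a Chow--K\"unneth decomposition. This proves (i).

Let $\Upsilon_0$ be the symmetrized component of $-\Upsilon$ in codimension $4n-2$. Lemma \ref{lem:factor} gives $L=L\circ\Upsilon_0\circ L$. So $\varepsilon=L\circ\Upsilon_0$ is a projector. Its image defines $\fv$, on which $\Upsilon_0$ is a nondegenerate form with inverse $L$. The divisors split off, giving $\fv=A^1(X)\oplus\ft$ with $\ft$ of rank $b$.

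Put $p_i(v)=\nu_i$, and define $p_i$ on $\fv$ by the class $-(\varepsilon\otimes1)\kappa_{i+1}'$. Then $p_1$ is the inclusion of $\fv$. We have $(1-\varepsilon)L=0$. So Proposition \ref{prop:int} and ($*$) show that $((1-\varepsilon)\otimes1)\kappa_{i+1}'$ takes values in $F_{i-1}$.

It follows that the $p_i$ generate $\mathrm{gr}^F\h(X)$, and that \eqref{eq:id} holds there for monomials in the $p_i$. By Proposition \ref{prop:int}, $\mathrm{gr}^F\h(X)$ is a Gaussian algebra, with $N=\Q v\oplus A^1(X)$. This proves (ii).

By Lemma \ref{lem:factor}, $\kappa_d$ lies in step $d$ of the product filtration, and its leading term is given by \eqref{eq:kappa}. By (a) and (b), the Chern classes and diagonals are polynomials in the $\kappa_d$. The divisors are classes $p_1(\gamma)$. So the ring in (iii) lies in $\bigoplus_{s\geq0}A^*(X^k)_{2s}$, and its projection to $A^*(X^k)_0$ lies in the ring $\cR$ of Proposition \ref{prop:inj}. That proposition gives (iii).
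\end{proof}

\begin{thebibliography}{99}
\bibitem{ADM} N. Addington, W. Donovan, C. Meachan, \emph{Moduli spaces of torsion sheaves on K3 surfaces and derived equivalences}, arXiv:1507.02597.
\bibitem{AK} A. Altman, S. Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. 35 (1980).
\bibitem{AV} S. Anan'in, M. Verbitsky, \emph{Any component of moduli of polarized hyperk\"ahler manifolds is dense in its deformation space}, arXiv:1008.2480.
\bibitem{Ar} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, arXiv:1001.3868.
\bibitem{Art} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).
\bibitem{BFMS} I. Barros, L. Flapan, A. Marian, R. Silversmith, \emph{On product identities and the Chow rings of holomorphic symplectic varieties}, arXiv:1912.13419.
\bibitem{Be} A. Beauville, \emph{On the splitting of the Bloch--Beilinson filtration}, in Algebraic cycles and motives, vol. 2, Cambridge, 2007.
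\bibitem{BV} A. Beauville, C. Voisin, \emph{On the Chow ring of a K3 surface}, J. Algebraic Geom. 13 (2004).
\bibitem{BKR} T. Bridgeland, A. King, M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).
\bibitem{Bu} T.-H. B\"ulles, \emph{Motives of moduli spaces on K3 surfaces and of special cubic fourfolds}, Manuscripta Math. 161 (2020).
\bibitem{CM} F. Charles, E. Markman, \emph{The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces}, Compos. Math. 149 (2013).
\bibitem{EGL} G. Ellingsrud, L. G\"ottsche, M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).
\bibitem{FT} L. Fu, Z. Tian, \emph{Motivic hyperk\"ahler resolution conjecture II: Hilbert schemes of K3 surfaces}, preprint.
\bibitem{Ha} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).
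\bibitem{IO} V. Ivanov, G. Olshanski, \emph{Kerov's central limit theorem for the Plancherel measure on Young diagrams}, in Symmetric functions 2001, Kluwer, 2002.
\bibitem{KKM} T. Kailath, S.-Y. Kung, M. Morf, \emph{Displacement ranks of matrices and linear equations}, J. Math. Anal. Appl. 68 (1979).
\bibitem{MZ} A. Marian, X. Zhao, \emph{On the group of zero-cycles of holomorphic symplectic varieties}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem{M1} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).
\bibitem{M2} E. Markman, \emph{On the monodromy of moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. 17 (2008).
\bibitem{M3} E. Markman, \emph{The Beauville--Bogomolov class as a characteristic class}, arXiv:1105.3223.
\bibitem{MM} E. Markman, S. Mehrotra, \emph{Integral transforms and deformations of K3 surfaces}, arXiv:1507.03108.
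\bibitem{MN} D. Maulik, A. Negu\c{t}, \emph{Lehn's formula in Chow and conjectures of Beauville and Voisin}, arXiv:1904.05262.
\bibitem{MSY} D. Maulik, J. Shen, Q. Yin, \emph{On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.
\bibitem{NOY} A. Negu\c{t}, G. Oberdieck, Q. Yin, \emph{Motivic decompositions for the Hilbert scheme of points of a K3 surface}, J. Reine Angew. Math. 778 (2021).
\bibitem{Ob} G. Oberdieck, \emph{Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces}, arXiv:2201.03833.
\bibitem{Pe} A. Perry, \emph{The semiregularity theorem for equivariant noncommutative varieties}, arXiv:2604.00511.
\bibitem{Pr} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).
\bibitem{SV} M. Shen, C. Vial, \emph{The Fourier transform for certain hyperk\"ahler fourfolds}, Mem. Amer. Math. Soc. 240 (2016).
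\bibitem{Vi} C. Vial, \emph{On the motive of some hyperk\"ahler varieties}, J. Reine Angew. Math. 725 (2017).
\bibitem{Vo} C. Voisin, \emph{On the Chow ring of certain algebraic hyper-K\"ahler manifolds}, Pure Appl. Math. Q. 4 (2008).
\bibitem{Vo2} C. Voisin, \emph{Chow rings, decomposition of the diagonal, and the topology of families}, Princeton, 2014.
\bibitem{Yin} Q. Yin, \emph{Finite-dimensionality and cycles on powers of K3 surfaces}, Comment. Math. Helv. 90 (2015).
\end{thebibliography}

\end{document}
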